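# SUBCONVEXITY FOR AUTOMORPHIC L–FUNCTIONS OF STEINBERG LEVEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We break convexity in the level aspect for cuspforms on $GL_n$, with $n\ge3$ odd, over an arbitrary number field, when the local components at the primes dividing a squarefree level are Steinberg. The bound holds for the standard $L$–function, and for convolutions with a fixed cuspform on $GL_m$ whenever $m$ divides $n+1$. Over $\mathbb Q$ it gives subconvexity for all even symmetric powers of newforms of squarefree level, and a power saving in the equidistribution of their mass.

1. Introduction
2. Poincaré series
3. Unwinding to Euler products
4. Norm of the Poincaré series
5. Subconvex bound

Appendix 1: Local integrals at Steinberg primes

Appendix 2: Vectors at bad places

## §1. Introduction

Second moments have long been the main route past the convexity bound
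$$L(\tfrac12,\pi)\ll C(\pi)^{1/4+\varepsilon}\tag{1.1}$$
where $C(\pi)$ is the analytic conductor. Diaconu and Garrett [DG1] obtained such moments for $GL_2$ over any number field from Poincaré series built out of local data, with the aims of breaking convexity and of passing to higher rank. They reached the first aim in the $t$–aspect in [DG2], and found moment identities in higher rank with Goldfeld [DGG]. Michel and Venkatesh [MV] settled subconvexity for $GL_2$ in all aspects. In arbitrary rank, there are bounds for uniformly growing archimedean parameters [N3], [N4], [Y], and for deeply ramified families on unitary groups [Ma], [HN].

Much less is known at squarefree level. The test case is the symmetric square of a newform of prime level $q$. Its component at $q$ is Steinberg, and its conductor drops to $q^2$. The second moment of Iwaniec and Michel [IM] recovers exactly (1.1). Munshi's preprint [Mu] announces a subconvex bound for this symmetric square, and Nelson [N2] showed that such a bound, uniform in character twists, implies one for twists by $GL_2$ at prime level. Mitra [Mi] recently treated symmetric squares of certain forms of level $p^2$ whose conductor does not drop, and describes the level aspect on $GL_3$ as open until then. For $n\ge4$ we know of no power saving at Steinberg level, only the logarithmic saving of [ST].

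Here we treat every odd rank. Let $F$ be a number field, $n\ge3$ odd, and $m$ a divisor of $n+1$. Let $\pi$ and $\tau$ be unitary cuspidal representations of $GL_n$ and $GL_m$ over $F$. Suppose that $\pi$ is an unramified twist of the Steinberg representation at each prime dividing a squarefree ideal $\mathfrak q$ of norm $q$. These primes contribute $q^{n-1}$ to the conductor of $\pi$. Measure everything else by
$$R=2\,C(\tau)\,C(\pi)/q^{n-1}.$$
We prove (Theorem 5.2) that there are $\delta>0$ and $A$, depending only on $n$ and $F$, such that
$$L(\tfrac12,\pi\times\tau)\ll R^A\,q^{\frac{m(n-1)}4-\delta}.\tag{1.2}$$
Convexity is the same bound with $\varepsilon$ in place of $-\delta$. The case $m=1$ is the standard $L$–function. No form of the Ramanujan conjecture is assumed.

For example, let $f$ be a holomorphic newform of fixed weight, squarefree level $q$ and trivial character. For every $j\ge1$ and every fixed cuspform $g$ on $GL_2$, (1.2) gives
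$$L(\tfrac12,\mathrm{Sym}^{2j}f)\ll q^{\frac j2-\delta},\qquad L(\tfrac12,\mathrm{Sym}^{2j}f\times g)\ll q^{j-\delta}.$$
The case $j=1$ shows that the mass of $f$ equidistributes on $SL_2(\mathbb Z)\backslash\mathbb H$ with error $O(q^{-\delta})$. Equidistribution was conjectured in [KMV] and proved in [N1] with a logarithmic rate. A power saving was known for sufficiently powerful levels [NPS].

The proof keeps $\pi$ fixed and estimates an amplified second moment of $L(\frac12,\sigma\times\pi)$ over $\sigma$ on $GL_{n+1}$. The Eisenstein series $\tau\boxplus\cdots\boxplus\tau$ is one term. This framework, including the use of the center of $GL_n$ to gain transversality, is due to Nelson [N3], [N4]; see also [Ma], [HN], [Y]. The new point is the family. The conductor of $\sigma\times\pi$ is $q^{n^2-1}$, so we can afford only $q^{(n^2-1)/2}$ forms $\sigma$, far fewer than there are at Iwahori level. The parahoric level of type $(2,2,\dots,2)$ has just this many. We show that it detects the Steinberg representation of $GL_n$, and that unramified $\sigma$ occur with full weight. The off-diagonal terms are then governed by operators on the Steinberg representation of a finite group. These operators need not have small norm. However, they are small outside a subspace which, by the Rankin–Selberg method, carries little of the mass of $\pi$.

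Section 2 specifies local data and winds them up into Poincaré series. Section 3 unwinds the two global integrals we need. Section 4 bounds the $L^2$ norm of the Poincaré series, and Section 5 derives (1.2) and its consequences. The appendices contain the local computations. The method does not cover even $n$, for a reason given at the end of Section 5.

## §2. Poincaré series

Put
$$n=2k-1,\qquad r=\frac{n+1}m,\qquad D=2k(k-1)=\frac{n^2-1}2=\frac{rm(n-1)}2.$$
Let $G=GL_{n+1}$, with center $Z$, and embed $H=GL_n$ in the upper left corner. Let $N$, $N_H$ be the upper unipotent subgroups and $K$, $K_H$ the standard maximal compact subgroups at a given place. Write $[H]=H(F)\backslash H(\mathbb A)$. Let $e$ be the last standard column vector of length $n+1$, and $e^*$ its transpose. For a prime $\mathfrak p$, the residue field is $\mathbb F$, and $p$ denotes its cardinality.

Fix a non-trivial character $\psi$ of $\mathbb A/F$. A Whittaker function $W$ of a unitary representation of $GL_d(F_v)$ has the Kirillov norm
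$$\|W\|^2=\int_{N_{d-1}\backslash GL_{d-1}}|W|^2,$$
which is $GL_d(F_v)$–invariant [Be], [Ba]. The exponents of all local components of $\pi$ and $\tau$ are at most $\frac12-\eta$ in absolute value, with $\eta=((n+1)^2+1)^{-1}$, by [LRS], [MS].

The letter $A$ denotes a constant depending on $n$ and $F$, which may change from line to line. We write $x\preccurlyeq y$ for $x\ll_\varepsilon R^Aq^\varepsilon y$. A product of bounded factors over the primes dividing $\mathfrak q$ is $\preccurlyeq1$.

Let $S$ consist of the archimedean places, the primes where $\tau$ ramifies, the primes outside $\mathfrak q$ where $\pi$ ramifies, and a sufficiently large fixed finite set of primes. Remove the primes of $S$ from $\mathfrak q$. This replaces $R$ by at most $O(R^A)$.

The hypotheses are stable under contragredients, so we may bound $L(s)=L(s,\tau\times\tilde\pi)$. Let $L^S$ omit the factors in $S$. These functions are entire, since $m\ne n$. By [Li], Rankin–Selberg $L$–functions at $1+\varepsilon$ are bounded by an arbitrarily small power of the conductor. Hence the convexity bound
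$$L^S(s)\preccurlyeq(1+|s|)^A\,q^{m(n-1)(1-\Re s)/2}\qquad(0\le\Re s\le1)\tag{2.1}$$
holds, and likewise for $L(s)$. We may therefore assume that $R\le q$ and that $q$ is large.

For a small constant $c_0>0$, let $\mathcal D$ be the set of $s\in(i\mathbb R)^r$ with distinct entries, $\sum s_i=0$ and $|s_i|\le c_0/\log q$. Put
$$\sigma_s=\tau|\det|^{s_1}\boxplus\cdots\boxplus\tau|\det|^{s_r}.$$
Its central character $\omega$ does not depend on $s$. When $r=1$, integration over $\mathcal D$ means evaluation at $0$.

*Data at primes dividing $\mathfrak q$.* Let $X$ be the set of flags $V_1\subset\dots\subset V_k=\mathbb F^{n+1}$ with $\dim V_j=2j$. Then $|X|=p^D(1+O(1/p))$. Let $\rho$ be the representation of $K$ on $L^2(X)$, with probability measure, and let $J\subset K$ be the stabilizer of a base flag $x_0$. A right $J$–invariant function $W$ defines an $L^2(X)$–valued function by
$$\mathbf W(g)(\kappa x_0)=W(g\kappa),\qquad\text{so that}\quad\mathbf W(g\kappa)=\rho(\kappa)^{-1}\mathbf W(g).$$
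Let $\Psi$ be the Iwahori-fixed Whittaker function of $\pi_{\mathfrak p}$ of norm $1$. In the same way it defines a function $\mathbf\Psi$ with values in $L^2$ of the complete flags in $\mathbb F^n$. Its values lie in the Steinberg representation $\mathrm{St}$ of $H(\mathbb F)$, of dimension $p^{n(n-1)/2}$.

**Proposition 2.2.** *Let $p$ be large in terms of $n$. There is an $H(\mathbb F)$–equivariant isometry $\iota:\mathrm{St}\to L^2(X)$ with the following property. Every unramified unitary generic representation $\sigma$ of $G(F_{\mathfrak p})$ with exponents at most $\frac12-\eta$ has a $J$–fixed Whittaker function $W$ of norm $1$ such that*
$$\int_{N_H\backslash H}\langle\mathbf W(h),\iota\mathbf\Psi(h)\rangle\,|\det h|^z\,dh=c_{\mathfrak p}\,p^{Dz}\,L(\tfrac12+z,\sigma\times\tilde\pi_{\mathfrak p}),\qquad|c_{\mathfrak p}|\gg p^{-D/2}.$$

**Proof:** See Appendix 1. ∎

*Data at bad places.* Here polynomial losses in $R$ are harmless.

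**Proposition 2.3.** *There are integers $c_v\ge1$ for finite $v\in S$, with $\prod p^{c_v}\ll R^A$, a factorizable Whittaker function $\Psi_S$ of $\pi_S$, and for each $s\in\mathcal D$ one, $W_S$, of $\sigma_{s,S}$, with these properties.*

*(a) Both are fixed by the principal congruence subgroups of level $\mathfrak p^{c_v}$.*

*(b) Their archimedean derivatives of any fixed order have norm $\ll R^A$.*

*(c) The function $Z_S(z)=\int_{N_H(F_S)\backslash H(F_S)}W_S\overline{\Psi}_S|\det|^z$ is entire, and $Z_S(0)\gg R^{-A}$. In vertical strips, $Z_S(z)\ll R^A(1+|z|)^{-B}$ for any fixed $B$.*

*In (b) and (c), $A$ may depend on the order and on $B$.*

**Proof:** See Appendix 2. ∎

At all other places take the spherical Whittaker functions with value $1$ at the identity. These choices define a cuspform $\mathbf f$ on $H$ with values in $\bigotimes_{\mathfrak p|\mathfrak q}\mathrm{St}$, and an Eisenstein series $\mathbf E_s$ on $G$ with values in $\mathcal V=\bigotimes_{\mathfrak p|\mathfrak q}L^2(X)$. (For $r=1$ the latter is a cuspform.) Write $\iota$ also for the tensor product of the local isometries.

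*The kernel.* Define an $\mathrm{End}(\mathcal V)$–valued function $\varphi=\bigotimes\varphi_v$ on $G(\mathbb A)$, equivariant under the center by $\omega^{-1}$, as follows.

- At $\mathfrak p\mid\mathfrak q$, it is supported on $ZK$ and equals $\rho$ on $K$.
- At finite $v\in S$, it is the idempotent attached to $K(\mathfrak p^{c_v})$.
- At other finite places, it is the idempotent attached to $K$.
- At infinity, it is the extension by $\omega^{-1}$ of one of two fixed continuous functions $\varphi_1,\varphi_2$ on $SL_{n+1}(F_\infty)$.

We choose $\varphi_1,\varphi_2$ from a parametrix for a high power $\Delta$ of an elliptic Laplacian (see [Ar], §4). They have arbitrarily small support, and
$$\mathbf E_s=\varphi_1(\Delta\mathbf E_s)+\varphi_2\mathbf E_s.\tag{2.4}$$
Here $(\varphi\mathbf E)(x)=\int_{Z\backslash G}\varphi(g)\mathbf E(xg)\,dg$. Take the support so small that
$$\big|\,g_{n+1,n+1}\,(g^{-1})_{n+1,n+1}-1\,\big|_v<\tfrac12\qquad(v\mid\infty,\ \ g\in\mathrm{supp}\,\varphi*\varphi^*),\tag{2.5}$$
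where $\varphi^*(g)=\varphi(g^{-1})^*$.

*The amplifier.* Let $M$ be a small fixed power of $q$. Let $\ell$ range over the primes outside $S$ and $\mathfrak q$ with norm in $[M,2M]$. There are $\gg M/\log M$ of them. Write $\lambda_\tau$ and $\lambda_s$ for the Dirichlet coefficients of the standard $L$–functions of $\tau$ and $\sigma_s$.

The product of the Satake parameters of $\tau_\ell$ has modulus $1$, and is a polynomial without constant term in $\lambda_\tau(\ell),\dots,\lambda_\tau(\ell^m)$. So for a small constant $c$ there is a least $j=j(\ell)\le m$ with $|\lambda_\tau(\ell^j)|\ge c^{m+1-j}$. By minimality,
$$\lambda_s(\ell^j)=\lambda_\tau(\ell^j)\sum_i N\ell^{-js_i}+O(c^{m+2-j}).$$
Thus there is $x_\ell$ of modulus $1$ with $\Re\,x_\ell\lambda_s(\ell^j)\gg1$ for all $s\in\mathcal D$. Let $t_\ell$ be the spherical Hecke operator on $G$ whose eigenvalue is the $\ell^j$–th Dirichlet coefficient, and put $\varphi^\sharp=\varphi*\sum_\ell x_\ell t_\ell$. Then
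$$\varphi^\sharp\mathbf E_s=\lambda(s)\,\varphi\mathbf E_s,\qquad|\lambda(s)|\gg M/\log M,\tag{2.6}$$
and likewise for $\Delta\mathbf E_s$.

For a bounded compactly supported function $\Theta:[H]\to\mathcal V$, the **Poincaré series** is
$$\mathcal P(\varphi,\Theta)(g)=\sum_{\gamma\in Z(F)\backslash G(F)}\int_{[H]}\varphi(x^{-1}\gamma g)^*\,\Theta(x)\,dx.$$
It is compactly supported modulo $Z(\mathbb A)G(F)$. With $\Phi=\varphi*\varphi^*$, unwinding gives
$$\langle\mathbf E,\mathcal P(\varphi,\Theta)\rangle=\int_{[H]}\langle(\varphi\mathbf E)(x),\Theta(x)\rangle\,dx,\tag{2.7}$$
$$\|\mathcal P(\varphi,\Theta)\|^2=\int_{[H]}\int_{[H]}\ \sum_{\gamma\in Z(F)\backslash G(F)}\langle\Phi(x^{-1}\gamma y)\Theta(y),\Theta(x)\rangle\,dx\,dy.\tag{2.8}$$
The same holds for $\varphi^\sharp$, with $\Phi^\sharp=\varphi^\sharp*\varphi^{\sharp*}$.

## §3. Unwinding to Euler products

From now on, $\Theta$ is $\iota\mathbf f$ restricted to $M^{-1}\le|\det x|\le M$. The integral to be estimated is
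$$I(s)=\int_{[H]}\langle\mathbf E_s(x),\Theta(x)\rangle\,dx.$$
It converges absolutely, by the rapid decay of $\mathbf f$ modulo the center.

**Theorem 3.1.** *For $s\in\mathcal D$,*
$$\prod_{i=1}^r|L^S(\tfrac12+s_i)|\preccurlyeq q^{D/2}\big(|I(s)|+M^{-1/2}\big).$$

**Proof:** Let $\mathcal J(y)$ be the integral of $\langle\mathbf E_s,\iota\mathbf f\rangle$ over the part of $[H]$ where $|\det x|=y$. Insert the Fourier expansion of $\mathbf E_s$ along the mirabolic subgroup. The degenerate terms attached to parabolics of type $(j,n+1-j)$, with $j<n$, integrate to zero because $\mathbf f$ is cuspidal. The constant term of type $(n,1)$ vanishes unless $m=1$. In that case it consists of Borel Eisenstein series on $H$, which are orthogonal to $\mathbf f$. Only the Whittaker term remains, as for cuspforms [JPSS]; compare [IY].

Thus, for $\Re z$ large and up to a fixed constant,
$$Z(z):=\int_0^\infty\mathcal J(y)\,y^z\,\frac{dy}y=c_{\mathfrak q}\,q^{Dz}\,Z_S(z)\prod_iL^S(\tfrac12+z+s_i),$$
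where $c_{\mathfrak q}=\prod c_{\mathfrak p}\succcurlyeq q^{-D/2}$. The right side is entire. By (2.1) and Proposition 2.3, the integral of $|Z(z)|$ over each of the lines $\Re z=\pm\frac12$ is $\preccurlyeq|c_{\mathfrak q}|q^{D/2}$. Mellin inversion gives
$$\mathcal J(y)\preccurlyeq|c_{\mathfrak q}|\,q^{D/2}\min(y,y^{-1})^{1/2}.$$
Hence $Z(0)-I(s)\preccurlyeq|c_{\mathfrak q}|q^{D/2}M^{-1/2}$. Divide by $c_{\mathfrak q}Z_S(0)$. ∎

The second unwinding controls the mass of $\mathbf f$. For a non-zero row vector $\xi$ or column vector $v$ in $F^n$, put
$$h_\xi(x)=\frac{|\det x|^{1/n}}{\|\xi x\|},\qquad h_v(x)=\frac{|\det x|^{-1/n}}{\|x^{-1}v\|},$$
where $\|\cdot\|$ is the product of the standard local norms. Let $\mathrm{ht}(x)$ be the maximum of all these.

Suppose that for each $\mathfrak p\mid\mathfrak q$ we have an $H(\mathbb F)$–equivariant map $Q_{\mathfrak p}$ from lines of row vectors in $\mathbb F^n$ to positive semi-definite operators on $\mathrm{St}$. Its trace is constant. A non-zero vector in $F_{\mathfrak p}^n$ gives such a line by scaling and reduction. Put $Q(\xi x)=\bigotimes Q_{\mathfrak p}(\xi x_{\mathfrak p})$.

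**Proposition 3.2.** *With integration over $[H]$ modulo the center of $H(\mathbb A)$,*
$$\int\sum_{\xi\in\mathbb P^{n-1}(F)}h_\xi(x)^{n+\varepsilon}\,\langle Q(\xi x)\mathbf f(x),\mathbf f(x)\rangle\,dx\preccurlyeq\prod_{\mathfrak p\mid\mathfrak q}\frac{\mathrm{tr}\,Q_{\mathfrak p}}{\dim\mathrm{St}}.$$
*The same holds for column vectors, with $h_v(x)$ and $Q(x^{-1}v)$.*

**Proof:** The sum is a mirabolic Eisenstein series at $1+\varepsilon/n$. Let $\xi_0=(0,\dots,0,1)$. The Rankin–Selberg method unwinds the integral to a constant times the product of the local integrals
$$\int_{K_H}\int_{N_{n-1}\backslash GL_{n-1}}\langle Q_v(\xi_0\kappa)\mathbf\Psi_v(u\kappa),\mathbf\Psi_v(u\kappa)\rangle\,|\det u|^{\varepsilon/n}\,du\,d\kappa,$$
where $Q_v=1$ for $v\nmid\mathfrak q$. The unramified factors give a partial $L(1+\varepsilon/n,\pi\times\tilde\pi)/\zeta_F(n+\varepsilon)$, which is $\preccurlyeq1$.

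A Whittaker function of level $\mathfrak p^c$ vanishes at $a\kappa$, with $a$ diagonal, unless $|a_i/a_{i+1}|\ll p^c$ for all $i$. So the powers of $|\det u|$ at the other finite places cost $\preccurlyeq1$ altogether. At archimedean places, multiplication by $a_i/a_{i+1}$ is effected by the Lie algebra, so these powers are absorbed by Proposition 2.3(b).

With the powers removed, the places in $S$ contribute $\ll R^A$. At $\mathfrak p\mid\mathfrak q$, the Hermitian form
$$(a,b)\mapsto\int\langle a,\mathbf\Psi(u)\rangle\langle\mathbf\Psi(u),b\rangle\,du$$
on $\mathrm{St}$ is $H(\mathbb F)$–invariant, because the Kirillov inner product is. It is therefore scalar, and it has trace $1$. So the local integral is $\mathrm{tr}\,Q_{\mathfrak p}/\dim\mathrm{St}$.

For column vectors, apply the argument to $x\mapsto\mathbf f({}^tx^{-1})$. This has the same levels and the same Petersson norm as $\mathbf f$, hence the same product of local norms. ∎

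Since $\mathrm{ht}\gg1$, taking $Q=1$ gives
$$\|\Theta\|^2\preccurlyeq1,\qquad\int_{\mathrm{ht}(x)>Y}\|\Theta(x)\|^2\,dx\preccurlyeq Y^{-n}\qquad(Y\ge1).\tag{3.3}$$

## §4. Norm of the Poincaré series

We begin over the residue field. For a subgroup $\Gamma$ of $G(\mathbb F)$, let $\mathrm{pr}_\Gamma$ be the projection of $L^2(X)$ to the $\Gamma$–fixed vectors. For an idempotent matrix $\Lambda$ of rank one, let
$$T_\Lambda=\{1+(z-1)\Lambda:z\in\mathbb F^\times\}.$$
Put $\Lambda_0=ee^*$ and $T=T_{\Lambda_0}$. Modulo the center of $G$, the group $T$ is the center of $H$. Hence *$T$ fixes the image of $\iota$*. For a non-zero column vector $v\in\mathbb F^n$, let $U(v)=\{1+x\,ve^*:x\in\mathbb F\}$, and put
$$Q_{\mathfrak p}(v)=\iota^*\mathrm{pr}_{U(v)}\,\iota+Cp^{-1/2},$$
with $C$ a large absolute constant. This depends equivariantly on the line through $v$.

**Lemma 4.1.** *We have $\mathrm{tr}\,Q_{\mathfrak p}\ll p^{-1/2}\dim\mathrm{St}$. If $\Lambda=t(e+v)(e^*+\xi)$ is idempotent, with $t\ne0$, $v\neq0$ a column and $\xi$ a row in $\mathbb F^n$, then*
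$$\iota^*\mathrm{pr}_{T_\Lambda}\,\iota\le Q_{\mathfrak p}(v).$$
*The same holds with the roles of rows and columns exchanged.*

**Proof:** Let $U\cong\mathbb F^n$ be the unipotent group of the last column. A $U$–orbit on $X$ is determined by the intersections $V_j\cap\mathbb F^n$. These give at most $k-1<n-1$ proper non-zero subspaces of $\mathbb F^n$. So, as a representation of $H(\mathbb F)$, the space $L^2(X)^U$ is a sum of spaces of functions on incomplete flags. It does not contain $\mathrm{St}$, and thus $\mathrm{pr}_U\iota=0$.

The group $H(\mathbb F)$ is transitive on the $p^n-1$ non-trivial characters of $U$. So the projections to their eigenspaces contribute equally to $\mathrm{tr}\,\iota^*\iota=\dim\mathrm{St}$. Exactly $p^{n-1}-1$ of these characters are trivial on $U(v)$. Hence $\mathrm{tr}\,\iota^*\mathrm{pr}_{U(v)}\iota\le p^{-1}\dim\mathrm{St}$, which proves the first claim.

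For the second, suppose first that $\xi\ne0$, and put $\beta=\xi v$. Let $\Gamma$ be the group of invertible matrices
$$g=\begin{pmatrix}1+c\,v\xi&b\,v\\ b'\xi&d\end{pmatrix}\qquad(b,b',c,d\in\mathbb F).$$
It has at most $p^4$ elements and contains $T$, $T_\Lambda$ and $U(v)$. Its elements with $b=b'=0$ and $d=1+c\beta$ form a central subgroup $\Gamma_0$ of order at least $p-1$. When $bb'd(1+c\beta)\ne0$, the set $\Gamma_0TgT$ has at least $(p-1)^3$ elements, and
$$\frac{bb'}{d(1+c\beta)}$$
is constant on it. The elements of $T_\Lambda$ have $b=b'=c=x$ and $d=1+x$, and then this invariant takes each value at most twice. So all but at most three elements of $T_\Lambda$ lie in such sets, with at most two in each.

We now use the multiplicity device of [SX]. Let $\lambda$ be an irreducible $\Gamma$–subspace of $L^2(X)$ on which $U(v)$ acts non-trivially. Since $T$ is transitive on the non-trivial characters of $U(v)$, we have $\dim\lambda\ge p-1$. For a $T$–fixed unit vector $a\in\lambda$, the quantity $|\langle ga,a\rangle|$ is constant on $\Gamma_0TgT$. By Schur orthogonality, the sum of its squares over $\Gamma$ is at most $p^4/(p-1)$. Therefore
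$$\sum_{g\in T_\Lambda}|\langle ga,a\rangle|^2\ll1,\qquad\text{and so}\qquad\langle\mathrm{pr}_{T_\Lambda}a,a\rangle\ll p^{-1/2}.$$
If $\xi=0$, take $\Gamma=T\cdot U(v)$, of order $p(p-1)$. Each $g\ne1$ in $T_\Lambda$ then has $|TgT|=(p-1)^2$, and the same conclusion follows.

All other irreducible $\Gamma$–subspaces are fixed by $U(v)$. Hence
$$\mathrm{pr}_T\,\mathrm{pr}_{T_\Lambda}\,\mathrm{pr}_T\le\mathrm{pr}_{U(v)}+Cp^{-1/2},$$
and we compress by $\iota$. Transpose-inverse gives the last assertion, since the argument used only that $\iota$ is an equivariant isometry. ∎

Let $Y$ be another small fixed power of $q$. Write $\Theta=\sum_{j\ge0}\Theta_j$, where $\Theta_0$ is the restriction to $\mathrm{ht}\le Y$, and $\Theta_j$ for $j\ge1$ is the restriction to $2^{j-1}Y<\mathrm{ht}\le2^jY$.

Choose a fundamental domain for $[H]$ inside a Siegel set. Its points are $x=ac$, where $c$ lies in a fixed compact set and $c_v\in K_H$ for $v\notin S$. Here $a=\mathrm{diag}(a_1,\dots,a_n)$ has positive real entries, placed at infinity so that $|a_i|=a_i$, and $a_i\gg a_{i+1}$. With $\alpha=(a_1\cdots a_n)^{1/n}$, the standard basis vectors show that
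$$(a_i/\alpha)^{\pm1}\ll\mathrm{ht}(x).\tag{4.2}$$

**Theorem 4.3.** *For either choice of $\varphi_\infty$,*
$$\|\mathcal P(\varphi,\Theta_j)\|^2\preccurlyeq M\,(2^jY)^{-1}\qquad(j\ge1),$$
$$\|\mathcal P(\varphi^\sharp,\Theta_0)\|^2\preccurlyeq M^{2-2\eta}+M^AY^{-1}+(MY)^Aq^{-1/4}.$$

**Proof:** *The cusp.* By (2.8) and the Schur test, the first norm is at most
$$\int_{[H]}\|\Theta_j(x)\|^2\sum_{\gamma\in Z(F)\backslash G(F)/H(F)}\ \int_{H(\mathbb A)}\|\Phi(x^{-1}\gamma y)\|\,dy\,dx.$$
Each inner integral is $\ll R^A$. The cosets $\gamma$ correspond to rational idempotents $\Lambda=\gamma\Lambda_0\gamma^{-1}$. If $\gamma$ contributes, then $a^{-1}\Lambda a$ lies in a fixed compact set of adelic matrices.

The lower right entry of $\Lambda$ is unchanged by conjugation by $H(\mathbb A)$. It is thus an algebraic integer, and by (2.5) it equals $1$. So $\Lambda$ is determined by its last row and column, and the number of possibilities is
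$$\ll\prod_i\max(a_i,a_i^{-1})\ll M\prod_i\max(a_i/\alpha,\alpha/a_i).$$
The last product is the square of the product of those $a_i/\alpha$ exceeding $1$. It is also the square of the product of those $\alpha/a_i$ exceeding $1$. Since $n$ is odd, one of these two products has at most $(n-1)/2$ factors. By (4.2) the count is $\ll M\,\mathrm{ht}(x)^{n-1}$. Now (3.3) gives the first bound.

*The diagonal.* In (2.8) for $\varphi^\sharp$ and $\Theta_0$, the terms $\gamma\in Z(F)H(F)$ unwind to
$$\int_{H(\mathbb A)}\int_{[H]}\langle\Phi^\sharp(h)\Theta_0(xh),\Theta_0(x)\rangle\,dx\,dh.$$
The $L^1$ norm of $\Phi^\sharp$ on $H(\mathbb A)$ is $\preccurlyeq M^A$. By (3.3) we may replace $\Theta_0$ by $\Theta$ with error $\preccurlyeq M^AY^{-1}$. The primes dividing $\mathfrak q$ then act as the identity, and the places in $S$ contribute $\ll R^A$.

At an amplifying prime $\ell$, let $t$ be one of $t_\ell$, $t_\ell^*$, $t_\ell*t_\ell^*$. Its Satake transform is bounded on the tempered spectrum, so $\|t\|_2\ll1$. Modulo the center it is supported on $O(1)$ double cosets, and $|t(g)|\ll\mathrm{vol}(KgK)^{-1/2}$. For $\mu\in\mathbb Z^n$ put $|\mu|=\sum|\mu_i|$ and $d(\mu)=\sum_{i<j}|\mu_i-\mu_j|$. On the $K_H$–double coset of type $\mu$ we get
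$$t\ll N\ell^{-\frac12d(\mu)-\frac12|\mu|}.$$
By the Satake isomorphism, that double coset acts on $\mathbf f$ by a scalar
$$\ll N\ell^{\frac12d(\mu)+(\frac12-\eta)|\mu|}.$$
It merely translates the cutoff in the determinant. So it contributes a factor $\ll M^{-\eta|\mu|}$.

The value of $t_\ell$ at the identity is $0$ or $N\ell^{-n(n+1)/2}$. Thus each pair $\ell\ne\ell'$ contributes $\preccurlyeq M^{-2\eta}$, and each pair $\ell=\ell'$ contributes $\preccurlyeq1$. The total is $\preccurlyeq M^{2-2\eta}$.

*The other terms.* Take $x,y$ in the fundamental domain and in the support of $\Theta_0$. By (4.2), their coordinates satisfy $a_i^{\pm1}\ll(MY)^A$. Suppose $\Phi^\sharp(x^{-1}\gamma y)\ne0$. Then the entries of $\mathrm{Ad}(\gamma^{\pm1})$ have archimedean size $\ll(MY)^A$ and a common denominator of norm $\ll M^A$, prime to $\mathfrak q$. So only $O((MY)^A)$ elements $\gamma$ occur. Fix one outside $Z(F)H(F)$.

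By (2.5), the lower right entry $t$ of $\Lambda=\gamma^{-1}\Lambda_0\gamma$ is non-zero. Hence
$$\Lambda=t(e+v)(e^*+\xi),\qquad(v,\xi)\ne(0,0).$$
Suppose that $v_i\ne0$; the case $\xi\neq0$ is symmetric. The primes $\mathfrak p\mid\mathfrak q$ dividing $t$ or $tv_i$ have product of norm $\ll(MY)^A$. At these primes take $Q_{\mathfrak p}=1$. At the others take $Q_{\mathfrak p}$ from Lemma 4.1.

Put $g=x^{-1}\gamma y$. At $\mathfrak p\mid\mathfrak q$, the kernel $\Phi^\sharp(g)$ is $\rho(g)$ up to a scalar of modulus $1$, and $g^{-1}Tg=T_{y^{-1}\Lambda y}$. Since $T$ fixes the image of $\iota$, Lemma 4.1 and the tensor product of its operator inequalities give
$$|\langle\rho(g)\iota\mathbf f(y),\iota\mathbf f(x)\rangle|\le\|\mathbf f(x)\|\,\|\mathrm{pr}_T\,\rho(g)\iota\mathbf f(y)\|\le\|\mathbf f(x)\|\,\langle Q(y^{-1}v)\mathbf f(y),\mathbf f(y)\rangle^{1/2}.$$
The rest of the kernel is $\preccurlyeq M^A$. Also $h_v(y)\gg(MY)^{-A}$. By Proposition 3.2 and the trace bound,
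$$\int\langle Q(y^{-1}v)\mathbf f(y),\mathbf f(y)\rangle\,dy\preccurlyeq(MY)^Aq^{-1/2},$$
the integral being over our range of $y$. Cauchy–Schwarz and (3.3) bound the contribution of $\gamma$ by $\preccurlyeq(MY)^Aq^{-1/4}$. Summing over $\gamma$ finishes the proof. ∎

## §5. Subconvex bound

Let $\mathbf e_s$ be the vector in the induced representation that gives $\mathbf E_s$. Put $S'=S\cup\{\mathfrak p\mid\mathfrak q\}$. Up to normalizing zeta factors, which are $\preccurlyeq1$, the squared norm of $\mathbf e_s$ is the leading Laurent coefficient of $L^{S'}(z,\sigma_s\times\tilde\sigma_s)$ at $z=1$ times $\prod_{v\in S'}\|W_v\|^2$. See [BPCZ], §8.1, and [FLO], Appendix A. Convexity for $(z-1)L(z,\tau\times\tilde\tau)$ then gives
$$\|\mathbf e_s\|^2+\|\Delta\mathbf e_s\|^2\preccurlyeq\prod_{i\ne j}|s_i-s_j|^{-1}.$$
In Langlands' spectral decomposition of $\|\mathcal P\|^2$, drop everything except the representations $\sigma_s$. This gives
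$$\int_{\mathcal D}\big(|\langle\mathbf E_s,\mathcal P\rangle|^2+|\langle\Delta\mathbf E_s,\mathcal P\rangle|^2\big)\prod_{i\ne j}|s_i-s_j|\,ds\preccurlyeq\|\mathcal P\|^2.$$

By (2.4), (2.6) and (2.7), the integral $I(s)$ is a sum of such inner products with the series $\mathcal P(\varphi,\Theta_j)$ for $j\ge1$, together with $\lambda(s)^{-1}$ times inner products with $\mathcal P(\varphi^\sharp,\Theta_0)$. Theorem 4.3 and Minkowski's inequality yield
$$\int_{\mathcal D}|I(s)|^2\prod_{i\ne j}|s_i-s_j|\,ds\preccurlyeq M^{-2\eta}+M^AY^{-1}+(MY)^Aq^{-1/4}.$$
Take $Y=M^{A+1}$, and then $M=q^{\delta_0}$ with $\delta_0>0$ so small that the first term dominates. By Theorem 3.1,
$$\int_{\mathcal D}\ \prod_i|L^S(\tfrac12+s_i)|^2\prod_{i\ne j}|s_i-s_j|\,ds\preccurlyeq q^{D-2\eta\delta_0}.\tag{5.1}$$
We can now prove the main result.

**Theorem 5.2.** *Let $F$ be a number field, $n\ge3$ odd, and $m\mid n+1$. There are $\delta>0$ and $A$, depending only on $n$ and $F$, with the following property. Let $\pi$, $\tau$ be unitary cuspidal representations of $GL_n$, $GL_m$ over $F$. Suppose that $\pi_{\mathfrak p}$ is an unramified twist of the Steinberg representation for all $\mathfrak p$ dividing a squarefree ideal of norm $q$. Then, for real $t$,*
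$$L(\tfrac12+it,\pi\times\tau)\ll_{n,F}\Big((1+|t|)\,C(\tau)\,\frac{C(\pi)}{q^{n-1}}\Big)^A\,q^{\frac{m(n-1)}4-\delta}.$$

**Proof:** Write $|L^S(\frac12)|=Vq^{m(n-1)/4}$, so that $V\preccurlyeq1$. By (2.1) and Cauchy's formula, the derivative of $L^S$ on the critical line near $\frac12$ is $\preccurlyeq q^{m(n-1)/4}$. So
$$|L^S(\tfrac12+s_i)|\ge\tfrac12|L^S(\tfrac12)|\qquad\text{for }|s_i|\le\varrho,$$
with some $\varrho\succcurlyeq V$ that is at most $c_0/\log q$. Restricting (5.1) to this region gives
$$V^{2r}\varrho^{r^2-1}\preccurlyeq q^{-2\eta\delta_0}.$$
Hence $V\preccurlyeq q^{-\delta_1}$ for some $\delta_1>0$. Twisting $\pi$ by $|\det|^{it}$ preserves the hypotheses and the set $S$. So the same saving holds on the whole critical line, with a factor $(1+|t|)^A$.

It remains to restore the Euler factors in $S$, which could be large at $\frac12$. Apply Phragmén–Lindelöf to $L^S$ between $\Re s=\frac12$ and $\Re s=1$. This saves $q^{2\eta\delta_1}$ over (2.1) on the line $\Re s=1-\eta$. The local factors have no poles to the right of $1-2\eta$, and on this line their product over the finite places of $S$ is $\ll R^A$. So $L(s)$ enjoys the same saving there. The functional equation transfers it to $\Re s=\eta$, and Phragmén–Lindelöf transfers it to $\Re s=\frac12$. Any $\delta<2\eta\delta_1$ will do. ∎

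**Corollary 5.3.** *Let $f$ be a holomorphic newform of weight $\kappa\ge2$, squarefree level $q>1$ and trivial character. Let $j\ge1$, and let $\tau$ be a unitary cuspidal representation of $GL_m$ over $\mathbb Q$ with $m\mid2j+2$. With $\delta>0$ and $A$ depending only on $j$,*
$$L(\tfrac12+it,\mathrm{Sym}^{2j}f\times\tau)\ll_j\big((1+|t|)\,\kappa\,C(\tau)\big)^A\,q^{\frac{mj}2-\delta}.$$

**Proof:** At each $p\mid q$, the form $f$ is an unramified twist of Steinberg, so it does not have complex multiplication. By [NT], $\mathrm{Sym}^{2j}f$ is cuspidal on $GL_{2j+1}$. It is Steinberg at $p\mid q$ and unramified at other primes. ∎

Let $\mu_f$ be the pushforward of $|f|^2y^{\kappa-2}\,dx\,dy$ from $\Gamma_0(q)\backslash\mathbb H$ to $SL_2(\mathbb Z)\backslash\mathbb H$, and let $\mu$ be the hyperbolic measure. Normalize both to have mass $1$.

**Corollary 5.4.** *There are absolute constants $\delta>0$ and $A$ such that, for $f$ as above and every smooth compactly supported $h$ on $SL_2(\mathbb Z)\backslash\mathbb H$,*
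$$\mu_f(h)=\mu(h)+O_h(\kappa^Aq^{-\delta}).$$

**Proof:** Let $g$ be an even Hecke–Maass cuspform of level $1$ and norm $1$. Odd forms have $\mu_f(g)=0$. The extension of Watson's formula in [N1], §4, and the Rankin–Selberg method give, in terms of completed $L$–functions,
$$|\mu_f(g)|^2\asymp\frac1q\cdot\frac{\Lambda(\frac12,\mathrm{Sym}^2f\times g)\,\Lambda(\frac12,g)}{\Lambda(1,\mathrm{Sym}^2f)^2\,\Lambda(1,\mathrm{Sym}^2g)},$$
$$|\mu_f(E_{\frac12+it})|\asymp\frac1{\sqrt q}\cdot\frac{|\Lambda(\frac12+it,\mathrm{Sym}^2f)\,\xi(\frac12+it)|}{\Lambda(1,\mathrm{Sym}^2f)\,|\xi(1+2it)|}.$$
Here $\xi$ is the completed zeta function, and the completions contain no power of $q$. The gamma quotients are polynomially bounded, and [HL] bounds the values at $1$ from below. Apply Corollary 5.3 with $j=1$ and $m=2,1$. Both periods are then $\ll q^{-\delta}$, with polynomial dependence on $\kappa$ and the spectral parameter. The spectral coefficients of $h$ decay rapidly, so the result follows. ∎

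**Concluding remarks:** The exponent $\delta$ is effective but small, and we have made no attempt to optimize it. The parity of $n$ is a real restriction on the method. For even $n$ the corresponding parahoric has type $(2,\dots,2,1)$ and index about $q^{n^2/2}$. This exceeds what convexity allows by $q^{1/2}$, more than our amplifier saves. We prove nothing for even $n$, and in particular nothing for odd symmetric powers.

## Appendix 1. Local integrals at Steinberg primes

We prove Proposition 2.2. Here $\psi$ is unramified, maximal compact subgroups have measure $1$, and $\delta_G$, $\delta_H$ are the modular characters of the Borel subgroups.

*Flags.* Consider words $(w_1,\dots,w_{2k})$ in which each of $1,\dots,k$ occurs twice. Such a word gives the flag $V_j=\langle e_i:w_i\le j\rangle$, and these flags represent the $N(\mathbb F)$–orbits on $X$. The $i$–th simple root subgroup fixes the flag unless $i$ is a *descent*, that is, unless $w_i>w_{i+1}$. The $k$ indices $k,\dots,n$ cannot all be descents. So the sum of the descents is at most
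$$(1+2+\dots+n)-k=D,$$
with equality only for the word $(k,\dots,1,k,\dots,1)$. Take $x_0$ to be the flag of this word, and let $X_0$ be its $N(\mathbb F)$–orbit.

Let $a_0\in H$ be diagonal, with $|a_i/a_{i+1}|=p$ for $i\ne k$ and $|a_k/a_{k+1}|=1$, where $a_{n+1}=1$. Then $|\det a_0|=p^D$. The character $\psi_0(u)=\psi(a_0ua_0^{-1})$ of $N(\mathbb F)$ is non-trivial on exactly the simple root subgroups with $i\neq k$. Define $\vartheta\in L^2(X)$ by $\vartheta(ux_0)=\psi_0(u)$ on $X_0$, and by $0$ elsewhere.

*The isometry.* Let $P\subset G(\mathbb F)$ be the mirabolic subgroup, and $N'$ the unipotent radical of type $(k,1,\dots,1)$. Let $\psi_1$ be $\psi_0$ or its inverse. By the theory of derivatives ([Z], §13), the representation
$$\rho_0=\mathrm{Ind}_{GL_k\cdot N'}^P(\mathrm{St}_k\otimes\psi_1)$$
is irreducible. Its dimension is
$$\dim\rho_0=p^{k(k-1)/2}\prod_{i=k+1}^n(p^i-1)=p^D(1+O(1/p)).$$

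Consider a representation of $G(\mathbb F)$ all of whose constituents have Borel-fixed vectors. We claim that *any non-zero $(N,\psi_1)$–eigenvector in it generates $\rho_0$ under $P$, and lies in the inducing space.* Indeed, the $(N',\psi_1)$–eigenspace lies in the Jacquet module of type $(k,k)$. So its $GL_k$–constituents have Borel-fixed vectors, and the only generic one is $\mathrm{St}_k$. Our vector is a Whittaker vector for $GL_k$, so it generates $\mathrm{St}_k$. Frobenius reciprocity gives the claim.

Apply this to $\vartheta$. The restriction of $\rho_0$ to $H(\mathbb F)$ is induced from $GL_k\cdot(N'\cap H)$. The Jacquet module of $\mathrm{St}$ of type $(k,k-1)$ is $\mathrm{St}_k\otimes\mathrm{St}_{k-1}$. So this restriction contains $\mathrm{St}$ exactly once, and the $(N_H,\psi_1)$–eigenvectors in $\mathrm{St}$ form a line. Let $\iota$ be an equivariant isometry onto this copy of $\mathrm{St}$. The compression of $\iota\iota^*$ to the inducing space is scalar, by Schur's lemma. Taking traces gives
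$$\|\iota^*\vartheta\|^2=\frac{\dim\mathrm{St}}{\dim\rho_0}\,\|\vartheta\|^2.\tag{A.1}$$

*The shape of the integral.* Let $W$ be any $J$–fixed Whittaker function of $\sigma$. Comparing left and right equivariance shows that $W(a\kappa)=0$ unless $|a_i/a_{i+1}|\le p$ at the descents of the word of $\kappa x_0$, and $|a_i/a_{i+1}|\le1$ at all other $i$. Thus $\mathbf W(h)$ vanishes for $|\det h|>p^D$. On $|\det h|=p^D$ it is supported on $N_Ha_0K_H$, and $\mathbf W(a_0)=W(a_0)\vartheta$.

Let $Z(z)$ be the integral in Proposition 2.2. By [JPSS], the quotient $Z(z)/L(\frac12+z,\sigma\times\tilde\pi_{\mathfrak p})$ is a Laurent polynomial in $p^z$. It has degree at most $D$, and the coefficient of $p^{Dz}$ is
$$c_{\mathfrak p}=\delta_H(a_0)^{-1}\langle\mathbf W(a_0),\iota\mathbf\Psi(a_0)\rangle.$$
The same degree bound holds for the dual integral, since transpose-inverse takes $J$ to a parahoric of the same type. The conductor exponent of $\sigma\times\tilde\pi_{\mathfrak p}$ is $(n+1)(n-1)=2D$. So the local functional equation shows that no power below $p^{Dz}$ occurs. This is the asserted formula.

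The vectors $\iota^*\mathbf W(a_0)$ and $\mathbf\Psi(a_0)$ lie on the same line of $\mathrm{St}$. By (A.1),
$$|c_{\mathfrak p}|^2=\frac{\|\mathbf W(a_0)\|^2}{\delta_H(a_0)}\cdot\frac{\dim\mathrm{St}}{\dim\rho_0}\cdot\frac{\|\mathbf\Psi(a_0)\|^2}{\delta_H(a_0)}.\tag{A.2}$$
We will show that the last factor is $\gg1/\dim\mathrm{St}$, and that the first is $\gg\|W\|^2$ for a suitable $W$.

*The Steinberg Whittaker function.* Let $I$ be the Iwahori subgroup of $H$. For $a$ diagonal and $w$ a permutation, call $aw$ *admissible* if $\psi$ is trivial on $N_H\cap awI(aw)^{-1}$. This means that $|a_i/a_{i+1}|\le p$ for all $i$, with equality only when $w^{-1}$ makes the $i$–th simple root negative. The function $\Psi$ vanishes at the other elements $aw$.

Every Iwahori double coset acts on $\Psi$ by a scalar of modulus $1$. Applying this to $IwI$ gives $|\Psi(w)|=p^{-l(w)}|\Psi(1)|$, where $l$ is the length. Now let $g$ be admissible and $b$ diagonal with $|b_i/b_{i+1}|\le1$. Applying it to $Ig^{-1}bgI$ gives $|\Psi(bg)|=\delta_H(b)|\Psi(g)|$. Together these show
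$$|\Psi(aw)|=\delta_H(a)\,p^{-l(w)}\,|\Psi(1)|\qquad(aw\text{ admissible}).$$
Therefore, for some constant $c>0$,
$$m(a):=\frac{\|\mathbf\Psi(a)\|^2}{\delta_H(a)}=c\,\delta_H(a)\sum_{w:\ aw\text{ admissible}}p^{-l(w)}.$$

Write $|a_i/a_{i+1}|=p^{1-\nu_i}$ with $\nu_i\ge0$ for $i<n$, and let $m_0$ be the value of $m$ at $\nu=0$. Relative to $\nu=0$, the factor $\delta_H(a)$ is multiplied by $p^{-\sum\nu_i\,i(n-i)}$. The least admissible length drops by at most $\sum_{\nu_i>0}i(n-i)$, with equality when just one $\nu_i$ is non-zero. Hence $m(a)\ll m_0$ for all $a$, and $m(a_0)\ge m_0$. Averaging the Kirillov norm over $K_H$,
$$1=\sum_{a:\ a_n=1}m(a)\,|\det a|\ll m_0\,p^{n(n-1)/2},$$
the sum being over diagonal matrices modulo units. So $m(a_0)\gg1/\dim\mathrm{St}$.

*The choice of $W$.* Realize $\sigma$ as the principal series induced from an unramified character $\chi$ of the Borel subgroup $B$. With $w_0$ the long Weyl element, a vector $f$ has Whittaker function
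$$W_f(g)=\int_Nf(w_0ug)\,\psi(u)^{-1}\,du.$$
The $K(\mathfrak p)$–fixed vectors are the functions on $B(\mathbb F)\backslash G(\mathbb F)$. Let $|f|$ be their $L^2$ norm for the probability measure.

By [T], the components of $\chi$ are unitary or occur in pairs $(\chi'|\cdot|^b,\chi'|\cdot|^{-b})$ with $\chi'$ unitary and $0<|b|\le\frac12-\eta$. Put each pair in adjacent positions. Order it so that $b<0$, except that $b>0$ for a pair in positions $k,k+1$.

The invariant form on $\sigma$ is the $L^2(K)$ pairing composed with the commuting rank-one intertwining operators of these pairs, normalized to fix the spherical vector. On $K(\mathfrak p)$–fixed vectors, each operator has eigenvalues $1$ and
$$\frac{p^{-2b}-p^{-1}}{1-p^{-1-2b}}\ll p^{-2b},$$
by [Ca]. The Kirillov norm is proportional to this form. The constant of proportionality is $O(1)$, by the Casselman–Shalika formula for the spherical vector [CS]. Thus, for all $K(\mathfrak p)$–fixed $f$,
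$$\|W_f\|^2\ll\beta\,|f|^2,\qquad\beta:=|\chi(w_0a_0w_0^{-1})|^2=\prod_{b<0}p^{-2b}.\tag{A.3}$$

Let $f$ be an $(N(\mathbb F),\psi_0)$–eigenvector. It generates $\rho_0$ under $P$. Schur orthogonality, applied to the functional $f'\mapsto W_{f'}(a_0)$, gives
$$\int_{K_H}|W_f(a_0\kappa)|^2\,d\kappa\ge\frac{|W_f(a_0)|^2}{\dim\rho_0}.$$
The left side is at most $\delta_H(a_0)\|W_f\|^2$. Hence
$$\delta_H(a_0)^{-1}|W_f(a_0)|^2\ll p^D\beta\,|f|^2.\tag{A.4}$$

One eigenvector attains this bound. Let $f_1(w_0u)=\psi_0(u)$ on the big cell, and let $f_1=0$ elsewhere. Its Whittaker integral at $a_0$ is the integral of a constant over the integral points of $N$. Since $\delta_G(a_0)=p^D\delta_H(a_0)$, we find
$$\delta_H(a_0)^{-1}|W_{f_1}(a_0)|^2=p^D\beta\ge p^D\beta\,|f_1|^2.\tag{A.5}$$

Now let $f_0$ be the characteristic function of the $J$–orbit of $Bw_0$, and take $W=W_{f_0}$. Let $f_2$ be the average of $\psi_0(u)^{-1}\,u\cdot f_0$ over $u\in N(\mathbb F)$. Then $W_{f_2}(a_0)=W(a_0)$. We show that $f_2$ is nearly proportional to $f_1$.

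Let $N_J$ be the stabilizer of $x_0$ in $N(\mathbb F)$, so that $|X_0|=|N(\mathbb F)|/|N_J|$. The stabilizer of $Bw_0$ is the lower triangular Borel subgroup. Counting roots shows that the $J$–orbit has $|N_J|(1+O(1/p))$ points. Of these, $|N_J|$ form $Bw_0N_J$, where $f_1=1$. Therefore
$$\frac{|\langle f_2,f_1\rangle|^2}{|f_1|^2}=\frac{|\langle f_0,f_1\rangle|^2}{|f_1|^2}=(1+O(1/p))\,\frac{|f_0|^2}{|X_0|}.$$

For an upper bound, give $X$ counting measure, and consider the equivariant map sending the point mass at $\kappa x_0$ to $\kappa f_0$. Its squared Hilbert–Schmidt norm is $|X|\,|f_0|^2$. The vector $f_2$ is the image of an $(N,\psi_0)$–eigenvector of squared norm $1/|X_0|$. That eigenvector generates $\rho_0$, on which the map is a multiple of an isometry. So
$$|f_2|^2\le\frac{|X|}{\dim\rho_0}\cdot\frac{|f_0|^2}{|X_0|}=(1+O(1/p))\,\frac{|f_0|^2}{|X_0|}.$$

Thus $f_2$ is a multiple of $f_1$ plus an eigenvector of norm $O(p^{-1/2}|f_2|)$. For large $p$, (A.4) and (A.5), followed by (A.3), give
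$$\delta_H(a_0)^{-1}|W(a_0)|^2\gg\frac{p^D\beta\,|f_0|^2}{|X_0|}\gg\frac{p^D\,\|W\|^2}{|X_0|}.$$
Finally, $\|\mathbf W(a_0)\|^2=|W(a_0)|^2|X_0|/|X|$. So the first factor in (A.2) is $\gg\|W\|^2$. After normalizing $W$, we have $|c_{\mathfrak p}|^2\gg p^{-D}$. This proves Proposition 2.2.

## Appendix 2. Vectors at bad places

We prove Proposition 2.3. The constructions are familiar: Howe's vectors at finite places, and Jacquet's description of the Kirillov model [J] at infinite places.

*Finite places.* Let $W_0$ be the Whittaker newvector of a generic representation of $GL_d(F_v)$, with $W_0(1)=1$. Suppose it is fixed by $K(\mathfrak p^c)$, with $c\ge1$. (At the finitely many primes where $\psi$ ramifies, first conjugate by a fixed diagonal matrix.)

For $j=1,\dots,d-1$, define $W_j$ by averaging the right translates of $W_{j-1}$ against $\psi^{-1}$. The average is over unipotent matrices with entries in $\mathfrak p^{-c_j}$ above the diagonal in column $j+1$, where $c_j=3^{j-1}c$. Then $W_j$ is fixed by $K(\mathfrak p^{3c_j})$. On $GL_j$, it is $W_{j-1}$ times the characteristic function of the condition that the last row be congruent to $(0,\dots,0,1)$ modulo $\mathfrak p^{c_j}$. A matrix satisfying this condition lies in $N_j\,GL_{j-1}\,K(\mathfrak p^{c_j})$.

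By induction, the restriction of $W_{d-1}$ to $GL_{d-1}$ is $W_0$ times the characteristic function of a set $\mathcal S$ with
$$N_{d-1}K(\mathfrak p^{Ac})\subset\mathcal S\subset N_{d-1}K(\mathfrak p^c),$$
the congruence subgroups now being those of $GL_{d-1}$. In particular, $W_{d-1}(1)=1$ and $\|W_{d-1}\|\ll1$.

Apply this to $\pi_v$ to get $\Psi_v$. Then apply it to $\sigma_{s,v}$, with $c$ at least the level of $\Psi_v$, to get $W_v$. The local zeta integral is the volume of $N_H\backslash\mathcal S$. It is independent of $z$ and is $\gg p^{-Ac}$. The exponents $c$ are bounded linearly in terms of the local conductor exponents, as required.

*Archimedean places.* Every smooth $\psi$–equivariant function on $GL_{d-1}$, compactly supported modulo $N_{d-1}$, is the restriction of a smooth Whittaker function $W$; see [J], and [Ke] for complex places. We need to bound the derivatives of $W$.

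Let $\mathfrak n_\psi$ be the span of the elements $x-d\psi(x)$ with $x\in\mathfrak n$, and let $\mathfrak z$ be the center of $U(\mathfrak{gl}_d)$. Then
$$U(\mathfrak{gl}_d)=\mathfrak n_\psi\,U(\mathfrak{gl}_d)+\mathfrak z\,U(\mathfrak{gl}_{d-1}).$$
Indeed, pass to the graded quotient for the Kazhdan filtration. The claim becomes the fact that a Hessenberg matrix with subdiagonal entries $1$ is determined polynomially by its upper left block and its characteristic polynomial.

The Whittaker functional kills the first summand. For $x\in U(\mathfrak{gl}_d)$ and $h\in GL_{d-1}$, apply the decomposition to $\mathrm{Ad}(h)x$. This expresses $(xW)(h)$ through derivatives of $W|_{GL_{d-1}}$ at $h$. The coefficients are polynomials in the entries of $h^{\pm1}$ and in the infinitesimal character. Suppose $W|_{GL_{d-1}}$ has fixed support and derivatives $\ll R^A$, and that the infinitesimal character has size $\ll R^A$. Then $\|xW\|\ll R^A$.

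Choose $\Psi_\infty$ to restrict to a fixed bump function on $GL_{n-1}$, with $\Psi_\infty(1)=1$. By invariance of the Kirillov norm and Sobolev's lemma, its derivatives on fixed compact subsets of $H(F_\infty)$ are $\ll R^A$. So $|\Psi_\infty|\ge\frac12$ on a ball of radius $\gg R^{-A}$ about $1$.

Fix a smooth compactly supported $b\ge0$ on $N_H\backslash H(F_\infty)$, equal to $1$ near the identity. Choose $W_\infty$ to restrict to $b\Psi_\infty$ on $H(F_\infty)$. Then
$$Z_\infty(z)=\int_{N_H\backslash H(F_\infty)}b\,|\Psi_\infty|^2\,|\det|^z.$$
This is entire and is $\gg R^{-A}$ at $z=0$. Integration by parts gives the decay in vertical strips. This proves Proposition 2.3.
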